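# Trace map on chiral differential operators and the higher genus Witten genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the chiral homology of a sheaf of chiral differential operators over a compact Riemann surface of any genus $g\ge1$, by means of an explicit trace map to the de Rham complex of the target. The trace of a canonical class is a genus generalizing Witten's. Its characteristic series is the reciprocal of an average, over the Jacobian, of a quotient of Riemann theta functions. We prove that for every $g\geq 2$ this genus determines all Pontryagin numbers.

**Contents.** 1. Introduction. 2. Conventions. 3. Chiral differential operators. 4. Chiral homology and the HKR map. 5. Construction of the trace map. 6. The higher genus Witten genus. 7. Examples. 8. Appendix.

## 1. Introduction

The Witten genus [W1] arises in physics as the partition function of a sigma model on a torus. Costello [C] obtained it rigorously from the Batalin–Vilkovisky (BV) quantization of the curved $\beta\gamma$-system on an elliptic curve. Gui and Li [GL] expressed the quantization of the free $\beta\gamma$-system on an elliptic curve as a trace map on chiral homology, in the sense of Beilinson and Drinfeld [BD]. Gui [G] extended this trace to all compact Riemann surfaces, still with a linear target, and proposed it as the starting point for a Witten genus in higher genus. We carry out that proposal for curved targets and compute the resulting genus.

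Let $X$ be a compact Riemann surface of genus $g\ge1$. Let $Y$ be a smooth complex variety of dimension $n$ with a sheaf $\mathcal D$ of chiral differential operators. For projective $Y$, such a sheaf exists exactly when $\mathrm{ch}_2(Y)=0$ [GMS].

When $g\ge2$ there is a second anomaly, $c_1(X)c_1(Y)$ [W2, N], which obstructs putting $\mathcal D$ on all of $X$. Assuming $c_1(Y)=0$ is not a useful remedy, since a projective manifold with $c_1=\mathrm{ch}_2=0$ is covered by an abelian variety. We instead choose a meromorphic one-form on $X$ with divisor $\sum 2m_p\,p$. It turns $\mathcal D$ into a sheaf of chiral algebras away from the divisor, and at each $p$ there is a canonical module generated by $K_Y^{-m_p}$. Let $H^{\mathrm{ch}}_\bullet(X,Y)$ be the chiral homology with these coefficients, computed on affine open subsets of $Y$ and glued.

**Theorem 1.1** (=Theorem 5.3). *An explicit trace map, defined by Feynman diagrams, induces an isomorphism*
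$$H^{\mathrm{ch}}_i(X,Y)\xrightarrow{\ \sim\ }H^{n(g+1)-i}(Y,\mathbb C).$$

In particular $H_0^{\mathrm{ch}}=0$ for $g\geq 2$ and $n>0$, so there is no partition function without insertions. For projective $Y$, integration over $Y$ gives a functional $\langle-\rangle_X$ on $H^{\mathrm{ch}}_{n(g-1)}(X,Y)$. Each $\mathbf a\in H^1(X,\mathcal O_X)$ determines a canonical class $s_{\mathbf a}$ of this degree. For $g=1$ it is a multiple of the vacuum.

To state its value, let $\theta$ be the Riemann theta function of a matrix $\Omega$ in the Siegel upper half space. For $v\in\mathbb C^g$ put
$$\boxed{\ \sigma_\Omega(v)=\int_{\mathbb C^g/(\mathbb Z^g+\Omega\mathbb Z^g)}\frac{\theta(z+v)}{\theta(z)}\,e^{2\pi i\,v^t(\operatorname{Im}\Omega)^{-1}\operatorname{Im}z}\,dz\ }\tag{1.1}$$
where $dz$ is the Haar probability measure. This is an even entire function with $\sigma_\Omega(0)=1$. For a closed oriented manifold $M$ with Pontryagin class $\prod(1+x_j^2)$, define
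$$\mathrm{Wit}_{\Omega,v}(M)=\int_M\prod_j\frac1{\sigma_\Omega(x_jv)}.$$
For $g=1$ this is the Witten genus. If $X$ has period matrix $\Omega$ and normalized differentials $\omega=(\omega_1,\dots,\omega_g)$, put $\mathbf a_v=-\pi\,v^t(\operatorname{Im}\Omega)^{-1}\bar\omega$.

**Theorem 1.2** (=Theorem 6.4). *If $Y$ is projective with $\mathrm{ch}_2(Y)=0$, then*
$$\langle s_{\mathbf a_v}\rangle_X=\mathrm{Wit}_{\Omega,v}(Y).$$

This is a case of an index formula (Theorem 6.1) which computes the trace on the whole commutative subalgebra generated by $\mathcal O_Y$.

The Witten genus of a string manifold is a modular form, so it records only a few Pontryagin numbers. Nothing is lost in higher genus.

**Theorem 1.3** (=Theorem 6.7). *Fix $g\ge2$. If $\mathrm{Wit}_{\Omega,v}(M)=0$ for all Riemann surfaces of genus $g$ and all $v$, then all Pontryagin numbers of $M$ vanish. Thus the genus $g$ Witten genus is injective on rational oriented bordism, and hence on rational string bordism.*

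We now describe the relation to earlier work. Alvarez and Singer [AS] obtained a higher genus cobordism invariant from the semiclassical limit of a supersymmetric path integral, and expressed it through theta functions. Up to complex conjugation, their bosonic operator has the form $\partial(\bar\partial+\mathbf a)$, with $\mathbf a$ built from a holomorphic spinor. The determinant in Theorem 6.3 is a regularized determinant of this operator for arbitrary $\mathbf a$. We do not compare the two invariants further.

Chiral homology of envelopes over affine bases is studied in [BD, §4.8], and the shape of Theorem 1.1 on one chart is to be expected from that work. Our proof uses the free trace of [G], the regularized integrals of [LZ], and Gelfand–Kazhdan descent as in [GGW]. Inserting the exponential of a flat connection into a trace is the method of [FFS, GL]. The reduction to one-loop diagrams is Costello's argument [C]. The one-loop integrals are of the kind called modular graph tensors in [DS], and the degeneration in Section 6.3 is the one used in [DGP]. As in [C], we work near constant maps and do not consider instantons.

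## 2. Conventions

- $X$ is connected and carries a symplectic homology basis. We identify $H^1(X,\mathcal O_X)$ with the span $\mathbb H$ of $\bar\omega_1,\dots,\bar\omega_g$. The dual basis of $\mathbb H^\vee$ is $\psi_1,\dots,\psi_g$.

- We fix a meromorphic one-form $\eta$ with divisor $\sum_{p\in Z}2m_p\,p$, for example the square of a meromorphic section of a theta characteristic. The finite set $Z$ is nonempty, and $m_p=0$ is allowed. Thus $\sum m_p=g-1$. On $X^\circ=X\setminus Z$ we use local coordinates $u$ with $du=\eta$.

- $Y$ is smooth, connected and separated. Its differential forms and cohomology are those of the associated complex manifold, unless they are called algebraic. Repeated indices are summed, complexes are graded cohomologically, and the Koszul sign rule applies.

- Let $\mu$ be a volume form on $X$, scaled so that $\int_X\mu=2\pi i$. Let $G(w,z)$ be the symmetric Green function, with $G-\log|w-z|^2$ smooth near the diagonal and $\int_w G\mu=0$. The propagator is $P(w,z)=\partial_wG(w,z)$. Off the diagonal,
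$$\bar\partial P=-\mu(w)+c^{rs}\,\omega_r(w)\wedge\bar\omega_s(z)\tag{2.1}$$
for an invertible matrix $(c^{rs})$. Stokes' theorem and the normalization of $G$ give
$$\int_w\bar\omega_r(w)\wedge P(w,z)=0,\qquad\int_zP(w,z)\wedge\mu(z)=0.\tag{2.2}$$

- $\mathcal A_k$ is the space of smooth $(k,\bullet)$-forms on $X^k$ with holomorphic poles along the divisors $z_i=z_j$ and $z_i=p$, $p\in Z$. We write $\mathrm{Res}$ for the sum of the residues along these divisors, computed from holomorphic Taylor expansions.

- $\mathrm{tr}_\omega:\mathcal A_k\to\mathbb C$ is $(2\pi i)^{-k}$ times the regularized integral of [LZ, §2], with the points of $Z$ treated as variables that are not integrated. It is an iterated principal value, independent of the order, and it agrees with the usual integral on integrable forms. It kills $\partial$-exact forms. Integration in one variable commutes with holomorphic derivatives in the others. Stokes' formula reads
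$$\mathrm{tr}_\omega(\bar\partial\alpha+\mathrm{Res}\,\alpha)=0.\tag{2.3}$$

## 3. Chiral differential operators

In this section we recall the local structure of $\mathcal D$ and construct its modules at the points of $Z$.

### 3.1. Charts and frames

The sheaf $\mathcal D$ is a Zariski sheaf of $\mathbb N$-graded vertex algebras with $\mathcal D_0=\mathcal O_Y$. By [GMS], $Y$ is covered by *charts*. A chart is an affine open set $U$ with étale coordinates $y^i$ and elements $\beta_i\in\mathcal D_1(U)$ such that
$$\beta_i(z)f(w)\sim\frac{\partial_if(w)}{z-w},\qquad\beta_i(z)\beta_j(w)\sim\frac{H_{ijk}\,\partial y^k(w)}{z-w}.$$
Here $f\in\mathcal O(U)$, and $H$ is a closed algebraic 3-form. Counting the letters $\beta$ gives an increasing filtration $F$ of $\mathcal D(U)$ with
$$\mathrm{gr}\,\mathcal D(U)=J(\mathcal O(U))\otimes\mathbb C[\partial^k\beta_i].$$
For a commutative algebra $B$, we write $J(B)$ for the differential algebra freely generated by $B$.

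Let $V$ be the completed $\beta\gamma$ vertex algebra. We write its elements as normally ordered symbols in $\mathbb C[[\gamma]][\partial\gamma,\partial^2\gamma,\dots;\beta,\partial\beta,\dots]$. The Lie algebra $\mathfrak g=V_1/\partial V_0$ acts on $V$ by zero modes. A *frame* at $y\in Y$ is a continuous graded isomorphism from the formal completion of $\mathcal D$ at $y$ to $V$.

We use Gelfand–Kazhdan descent [GGW, Part I] in the following form. The frames inducing a given basis of $T_yY$ form a torsor under a pro-unipotent group. Hence there is a smooth $GL_n$-equivariant family of frames $\varphi$ over the linear frame bundle $\mathrm{Fr}\to Y$, and any two such families are homotopic. The family determines a $\mathfrak g$-valued one-form $A$ on $\mathrm{Fr}$ with
$$d\varphi(v)=A_{(0)}\varphi(v)\quad(v\in\mathcal D),\qquad dA=\tfrac12[A,A].\tag{3.1}$$
On vertical vectors, $A$ takes values in the linear elements $\xi^i_j\gamma^j\beta_i$.

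Write $A=A^i(\gamma)\beta_i+\alpha_k(\gamma)\partial\gamma^k$. Then $e^i=A^i(0)$ is the soldering form, and $\partial_j\partial_kA^i(0)$ is horizontal. Its $(0,1)$-part is $R^i_{jk}=-\bar\partial\Gamma^i_{jk}$, where $\Gamma$ is the torsion-free connection given by the 2-jets of the frames. So $R$ represents the Atiyah class. If $x_j$ are the Chern roots of $Y$, then in Dolbeault cohomology
$$\big[\operatorname{tr}\big((R^i_{jk}\wedge e^k)^l\big)\big]=(2\pi i)^l\sum_jx_j^l.\tag{3.2}$$

On a chart we also have the *coordinate frames*
$$\varphi_y(f)=f(y+\gamma),\qquad\varphi_y(\beta_i)=\beta_i+B_{ik}(y;\gamma)\,\partial\gamma^k,$$
where $B$ is a constant multiple of the radial primitive of $H(y+\gamma)$. For these frames
$$A=dy^i\beta_i+A',\tag{3.3}$$
where $A'$ contains no $\beta$ and its Taylor coefficients are algebraic one-forms on $U$.

### 3.2. Modules at the points of $Z$

The coordinates $u$ differ by translations, so $\mathcal D(U)\otimes\omega_{X^\circ}$ is a chiral algebra on $X^\circ$. On a chart, $\partial y^i\,\beta_i$ is a conformal vector, because $\varphi_y$ sends it to $\partial\gamma^i\beta_i$. By [FB], this vector extends the chiral algebra to $X$. Let $\mathcal M_p(U)$ be its vacuum module at $p\in Z$. We denote the vacuum vector by $\mathrm{vol}^{-m_p}$, where $\mathrm{vol}=dy^1\wedge\dots\wedge dy^n$.

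**Lemma 3.1.** *The $\mathcal M_p(U)$ glue to a sheaf of modules over the chiral algebra on $X^\circ$, generated by $K_Y^{-m_p}$. If $v\in\mathcal D_1$ lifts the vector field $\xi$, then $\mathrm{Res}_p(v\eta)$ acts on $K_Y^{-m_p}$ as the Lie derivative along $\xi$.*

*Proof.* Let $t$ be a coordinate centered at $p$, and put $m=m_p$. The constant term of $du(t')/(u(t')-u(t))$ at $t'=t$ is $\frac12d\log(du/dt)$. Point splitting therefore relates the fields of $v$ in the two coordinates:
$$v^u\,du=v^t\,dt-\tfrac12(\operatorname{div}\xi)\,d\log\frac{du}{dt}.\tag{3.4}$$
The divergence is taken with respect to $\mathrm{vol}$. Since $d\log(du/dt)$ has residue $2m$, the residue of (3.4) acts on $h\,\mathrm{vol}^{-m}$ by $h\mapsto\xi h-mh\operatorname{div}\xi$. This is the Lie derivative.

Suppose a second chart structure has $\mathrm{vol}'=f\,\mathrm{vol}$. By (3.4), its field for $v$ is
$$v^t+\frac{\xi f}{f}\Big(\frac mt+\text{regular}\Big).$$
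All regular modes of this field kill $f^{-m}\mathrm{vol}^{-m}$. For the zero mode this is the identity $\xi(f^{-m})+mf^{-m-1}\xi f=0$, and for the others it follows from the grading. The regular modes of functions also kill this vector.

The fields whose regular modes kill a given vector form a vertex subalgebra. Hence there is a unique module map $\mathcal M'_p\to\mathcal M_p$ sending the vacuum to $f^{-m}\mathrm{vol}^{-m}$. By uniqueness, these maps satisfy the cocycle condition and are invertible. ∎

The gluing maps preserve $F$, and $F_0\mathcal M_p(U)=J(\mathcal O(U))\otimes_{\mathcal O(U)}K_Y^{-m_p}(U)$.

Let $V_p$ be the vacuum module of $V$ at $p$. The same proof in the formal completion shows that a frame induces a module map $\varphi:\mathcal M_p\to V_p$. Equation (3.1) holds for this map, with $A_{(0)}=\mathrm{Res}_p(A\eta)$. Indeed, it holds on $K_Y^{-m_p}$ because Taylor expansions of tensors are horizontal for the Lie derivative, and it extends to $\mathcal M_p$ by the Leibniz rule.

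## 4. Chiral homology and the HKR map

We first fix the chain complexes. We then compute the chiral homology of the commutative algebras that occur in $\mathrm{gr}\,\mathcal D$.

### 4.1. Chiral chains

Let $C(U)$ be the Dolbeault chiral chain complex of $\mathcal D(U)$ with coefficients in the modules $\mathcal M_p(U)$; see [BD, §4.2] and [G, §4.1]. It depends only on the chiral algebra over $X^\circ$ and on the modules, and it is bounded above.

Choose a finite cover of $Y$ by charts. We define $H_i^{\mathrm{ch}}(X,Y)$ to be the cohomology in degree $-i$ of the total Čech complex of $U\mapsto C(U)$. Theorem 5.3 shows that the cover does not matter.

All our functionals factor through a smaller complex,
$$\bar C(U)=\bigoplus_{k\ge0}\Big(\mathcal A_k\otimes\mathcal D(U)^{\otimes k}\otimes\bigotimes_{p\in Z}\mathcal M_p(U)\Big/\text{total derivatives}\Big)_{\mathfrak S_k}.$$
A $(k,q)$-form has degree $q-k$. Total derivatives are the images of the operators $\partial/\partial u_i+\partial^{(i)}$, where $\partial^{(i)}$ is translation on the $i$-th factor. The differential is $d=\bar\partial+\mathrm{Res}$, with residues taken after the operator product expansion.

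The chain map $C(U)\to\bar C(U)$ replaces the homotopy colimit by the colimit and each de Rham complex by its top cokernel. It also restricts forms in the module variables to the points $p$. We do not need it to be a quasi-isomorphism.

Define $\bar C(V)$ in the same way, using the modules $V_p$. For $\xi\in\mathfrak g$, let $\iota_\xi$ be exterior multiplication by the one-point chain $\eta\otimes\xi$. Let $L_\xi$ be the sum of the actions of the zero mode of $\xi$ on all factors, including the modules. The operators $\iota_\xi$ anticommute, and taking residues at the new point gives
$$[d,\iota_\xi]=L_\xi,\qquad[L_\xi,\iota_{\xi'}]=\iota_{[\xi,\xi']}.\tag{4.1}$$

### 4.2. The HKR map

Let $B$ be a smooth commutative algebra. Regard $\mathcal R_B=J(B)\otimes\mathbb C[\partial^k\beta_i]$ as a commutative chiral algebra on $X$, with the $\beta_i$ of weight one. Let $C(\mathcal R_B)$ be its chiral chain complex with vacuum modules at $Z$. Put
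$$\mathcal O_B=\Lambda_B(\Omega^1_B\otimes\mathbb H^\vee)[b_i^r,\chi_i],$$
with zero differential. The $b_i^r$ have degree $0$, while $df\otimes\psi_r$ and $\chi_i$ have degree $-1$.

Consider the substitution
$$f\mapsto f+(df\otimes\psi_r)\,\bar\omega_r,\qquad\beta_i\mapsto\beta_i^\circ=b_i^r\omega_r+\chi_i\mu,$$
extended so as to commute with holomorphic derivatives. At the points of $Z$ we set antiholomorphic differentials to zero. The substitution is multiplicative, since a product of two $(0,1)$-forms on $X$ vanishes. Following it by $\mathrm{tr}_\omega$ gives a map
$$\mathrm{ev}:C(\mathcal R_B)\to\mathcal O_B,$$
which is natural in $B$ and is a chain map by (2.3).

**Proposition 4.1.** *The map $\mathrm{ev}$ is a quasi-isomorphism.*

*Proof.* Suppose first that $B$ is a polynomial ring in $N$ variables. Then $\mathcal R_B$ is the free commutative chiral algebra on the bundle $E=\omega_X^N\oplus\mathcal O_X^n$. Its chiral homology is $\mathrm{Sym}(H^\bullet(X,E)[1])$ [BD, 4.6.2], and inserting vacuum modules does not change chiral homology [BD, §4.4]. Both statements respect polynomial degree.

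In each polynomial degree, the source and target of $\mathrm{ev}$ therefore have homology of the same finite dimension. Products of one-point linear chains with harmonic coefficients are cycles. By Serre duality their images span $\mathcal O_B$. This proves the polynomial case.

In general, choose a simplicial resolution $B_\bullet\to B$ by finitely generated polynomial rings. Since $B$ is smooth, $\Omega^1_{B_\bullet}\to\Omega^1_B$ is a weak equivalence, and so are its symmetric and exterior powers [Q]. Thus $\mathcal O_{B_\bullet}\to\mathcal O_B$ is a weak equivalence.

Filter $J(B)$ by powers of its ideal of positive weight. The filtration is finite in each weight, and its associated graded algebra is $\mathrm{Sym}_B(\bigoplus_{k\ge1}\Omega^1_B)$. The same holds for each $B_j$. Hence $\mathcal R_{B_\bullet}\to\mathcal R_B$ is a weak equivalence too.

Each term of the chiral complex is a sum of tensor powers of $\mathcal R_B$, tensored with vector spaces independent of $B$. So $C(\mathcal R_{B_\bullet})$ resolves $C(\mathcal R_B)$ term by term. These complexes are bounded above, and the result follows by totalization. ∎

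Take the part without $\beta$ and include the line bundles $K_Y^{-m_p}$. We obtain a quasi-isomorphism, independent of the chart structure,
$$\mathrm{ev}:F_0C(U)\xrightarrow{\ \sim\ }\Gamma\big(U,\Lambda(\Omega_Y^1\otimes\mathbb H^\vee)\otimes K_Y^{1-g}\big).\tag{4.2}$$
Thus a global section of $\Lambda^j(\Omega^1_Y\otimes\mathbb H^\vee)\otimes K_Y^{1-g}$ defines a class in $H_j^{\mathrm{ch}}(X,Y)$.

On a chart, write $\psi_r^i=dy^i\otimes\psi_r$. For $\mathbf a=a^r\bar\omega_r$ put
$$s_{\mathbf a}=\prod_{i=1}^n\Big(a^r\frac{\partial}{\partial\psi^i_r}\Big)\Big(\prod_{i,r}\psi_r^i\Big)\otimes\mathrm{vol}^{1-g}.$$
The three factors transform as $K_Y^{-1}$, $K_Y^g$ and $K_Y^{1-g}$. So $s_{\mathbf a}$ is globally defined, and it gives a class in $H^{\mathrm{ch}}_{n(g-1)}(X,Y)$.

## 5. Construction of the trace map

We construct the trace for $V$ first, and then twist it by the connection $A$.

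### 5.1. Trace map on the formal $\beta\gamma$-system

Introduce even variables $x^i$ and the background fields $\gamma^{\circ i}=x^i+\psi_r^i\bar\omega_r$ and $\beta_i^\circ$. For a chain $c$ of $V$, let $\mathcal W(c)$ be the sum over all ways of contracting some pairs of letters $(\beta_i,\gamma^i)$ and replacing the remaining letters by background fields. The rules are as follows.

- A contraction between different insertions is the appropriate derivative of $P(w,z)$.
- A contraction within one insertion uses the regular part $P(w,z)-du(w)/(u(w)-u(z))$, differentiated and then restricted to the diagonal.
- At $p\in Z$ we use a coordinate $t$ in place of $u$, and set $d\bar t=0$.

By the Wick theorem in the form [G, §5.2], $\mathcal W$ is independent of the coordinate $t$, preserves total derivatives, and commutes with $\mathrm{Res}$. These statements are local, and the proof is unchanged when one of the colliding points is held at $p$. Put
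$$\mathrm{Tr}_0=\mathrm{tr}_\omega\circ\mathcal W:\bar C(V)\to\mathbb C[[x]][b,\psi,\chi].$$

Let $T$ be the operation that sets $x=b=0$ and takes the coefficient of the product of all $\chi_i$ and $\psi^i_r$. We regard it as a map to $\mathbb C[n(g+1)]$, and set $\mathcal T=T\circ\mathrm{Tr}_0$.

**Lemma 5.1.** *With signs given by (2.1) and the Koszul rule, let*
$$\Delta=\pm\frac{\partial^2}{\partial x^i\partial\chi_i}\pm c^{rs}\frac{\partial^2}{\partial b_i^r\partial\psi_s^i}.$$
*Then $\mathrm{Tr}_0\circ d=-\Delta\circ\mathrm{Tr}_0$ and $\mathcal T\circ d=0$. Moreover, $\mathcal T\circ\iota_\xi=0$ for every linear element $\xi=\xi^i_j\gamma^j\beta_i$.*

*Proof.* The background fields are $\bar\partial$-closed. By (2.1), applying $\bar\partial$ to a propagator or to its regular part has the same effect as applying $\Delta$ to two background letters. Hence $\bar\partial\mathcal W(c)=\mathcal W(\bar\partial c)+\Delta\mathcal W(c)$, and (2.3) gives the first identity. Each term of $\Delta$ differentiates in an odd variable, so $T\Delta=0$. This gives the second.

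For the last claim, integrate first over the position $w$ of $\xi$. If both letters of $\xi$ are contracted, there is no $d\bar w$ and the integral vanishes. If exactly one is contracted, the integral is a derivative of one of the integrals (2.2). If neither is contracted, we get a combination of $x^j\chi_i$ and $b_i^r\psi_r^j$, whose multiples are killed by $T$. ∎

### 5.2. Trace map on chiral differential operators

The operator $\iota_A$ is even, and it is nilpotent because $A$ is a one-form. For $c\in C(U)$ define
$$\boxed{\ \mathrm{Tr}_{\mathcal D}(c)=\mathcal T\big(e^{\iota_A}\varphi(c)\big).\ }$$
At $x=0$, every undifferentiated $\gamma$ is either contracted with a $\beta$ or replaced by an odd variable times a $(0,1)$-form. So only finitely many Taylor coefficients of $A$ and $\varphi(c)$ occur, and $\mathrm{Tr}_{\mathcal D}(c)$ is a smooth form on $\mathrm{Fr}|_U$.

**Proposition 5.2.** *The form $\mathrm{Tr}_{\mathcal D}(c)$ descends to $U$, and*
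$$\mathrm{Tr}_{\mathcal D}:C(U)\to\Omega^\bullet_{C^\infty}(U)[n(g+1)]$$
*is a chain map compatible with restriction. Up to chain homotopy, it is independent of the family of frames.*

*Proof.* Let $D=d_{\mathrm{Fr}}+d$. From (4.1) we get $[D,\iota_A]=\iota_{dA}-L_A$ and $[L_A,\iota_A]=\iota_{[A,A]}$. Therefore
$$e^{-\iota_A}De^{\iota_A}=D-L_A+\iota_{dA-\frac12[A,A]}.$$
By (3.1), the right side sends $\varphi(c)$ to $\varphi(dc)$. Applying $\mathcal Te^{\iota_A}$ and using $\mathcal Td=0$, we find $d_{\mathrm{Fr}}\mathrm{Tr}_{\mathcal D}(c)=\mathrm{Tr}_{\mathcal D}(dc)$.

Contracting $\mathrm{Tr}_{\mathcal D}(c)$ with a vertical vector inserts $\iota_\xi$ for a linear $\xi$, which gives zero by Lemma 5.1. Thus $\mathrm{Tr}_{\mathcal D}(c)$ and its differential are both horizontal. The fibers of $\mathrm{Fr}$ are connected, so the form descends.

Finally, a homotopy between two families of frames gives the same construction over $U\times[0,1]$. Integration over $[0,1]$ is the required chain homotopy. ∎

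**Theorem 5.3.** *On every chart, $\mathrm{Tr}_{\mathcal D}$ is a quasi-isomorphism. Consequently*
$$H_i^{\mathrm{ch}}(X,Y)\cong H^{n(g+1)-i}(Y,\mathbb C).$$

*Proof.* By Proposition 5.2 we may use the coordinate frames. A vertex $dy^i\beta_i$ whose $\beta$ is contracted has no antiholomorphic differential, so it integrates to zero. By (3.3),
$$\mathrm{Tr}_{\mathcal D}(c)=T\Big(e^{dy^i\chi_i}\,\mathrm{Tr}_0\big(e^{\iota_{A'}}\varphi_y(c)\big)\Big).\tag{5.1}$$
This form is algebraic. By Grothendieck's comparison theorem [Gr], it suffices to prove that (5.1) is a quasi-isomorphism to the shifted algebraic de Rham complex $\Omega^\bullet(U)[n(g+1)]$.

Filter $C(U)$ by the total number of $\beta$'s. By Proposition 4.1, the first page of the spectral sequence is
$$E_1=\mathcal O(U)[b,\psi,\chi],$$
with filtration degree equal to the degree in $b$ and $\chi$.

To find $d_1$, consider the filtered map $c\mapsto\mathrm{Tr}_0(\varphi_y(c))|_{x=0}$. Its associated graded map is $\mathrm{ev}$. We have $\partial_{x^i}\mathrm{Tr}_0=\mathrm{Tr}_0L_{\beta_i}$. By (3.1) and (3.3), $\partial_{y^i}\varphi_y(c)$ differs from $L_{\beta_i}\varphi_y(c)$ by a term of lower filtration. Lemma 5.1 now shows that $d_1$ is $-\Delta$ with $\partial_x$ replaced by $\partial_y$.

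Thus $(E_1,d_1)$ is the tensor product of two complexes. The first is $\mathcal O(U)[\chi]$. Multiplying by $e^{dy^i\chi_i}$ and taking the top coefficient in $\chi$ identifies it with $\Omega^\bullet(U)$, up to signs. The second is $\mathbb C[b,\psi]$ with differential $\pm c^{rs}\partial_{b_i^r}\partial_{\psi^i_s}$. Since $(c^{rs})$ is invertible, this is a polynomial de Rham complex, whose cohomology is spanned by $\prod\psi_r^i$. It follows that
$$h\mapsto T(e^{dy^i\chi_i}h)\tag{5.2}$$
induces an isomorphism from the cohomology of $(E_1,d_1)$ to that of $\Omega^\bullet(U)$.

Give $\Omega^\bullet(U)$ the filtration $F_k=\Omega^{\ge n-k}(U)$. If $c\in F_kC(U)$, at most $k$ of the $n$ variables $\chi_i$ in (5.1) come from $c$. So (5.1) has form degree at least $n-k$. In degree exactly $n-k$ there is no vertex $A'$ and no contraction. Hence $\mathrm{Tr}_{\mathcal D}$ is filtered and induces (5.2) on $E_1$.

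It is therefore an isomorphism on $E_2$. Both filtrations are exhaustive and bounded below, so it is a quasi-isomorphism. Intersections of charts are charts, and the last assertion follows by comparison with the Čech–de Rham complex. ∎

## 6. The higher genus Witten genus

In this section we evaluate the trace, identify it with (1.1), and determine what it detects.

### 6.1. The index formula

For $k\ge2$, with $z_0=z_k$, put
$$w_{r_1\dots r_k}=\mathrm{tr}_\omega\prod_{l=1}^k\bar\omega_{r_l}(z_l)\wedge P(z_l,z_{l-1}).$$
For $k\ge3$ this integral converges absolutely. Let $R_r$ be the matrix $(R^i_{jk}\psi_r^k)$. Define the *Witten class of $Y$ along $X$* by
$$W_X=\exp\sum_{k\ge2}\frac1k\,w_{r_1\dots r_k}\operatorname{tr}(R_{r_1}\cdots R_{r_k}).$$
It is a $\bar\partial$-closed element of $\bigoplus_k\Omega^{0,k}(Y,\Lambda^k(\Omega^1_Y\otimes\mathbb H^\vee))$, built from the classes considered in [Ka].

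**Theorem 6.1.** *For every $c\in F_0C(U)$,*
$$\mathrm{Tr}_{\mathcal D}(c)=T\big(e^{e^i\chi_i}\,\mathrm{ev}(c)\,W_X\big).$$

*Proof.* Expand $\mathcal W(e^{\iota_A}\varphi(c))$ in graphs. Draw each contraction as an arrow from the insertion containing the $\beta$ to the one containing the $\gamma$. The insertions of $c$ have no outgoing arrows, and each vertex $A$ has at most one.

Suppose a vertex at $w$ has an outgoing arrow but no incoming arrow. Its integral is a combination of derivatives of $\int_w\bar\omega_r(w)\wedge P(w,z)$, which vanishes by (2.2). In all other graphs, every vertex that emits an arrow also receives one. Counting arrows, each such vertex receives exactly one, and no other insertion receives any. So these graphs are unions of oriented cycles and isolated insertions.

We now evaluate the components at $x=b=0$.

The insertions of $c$ give $\mathrm{ev}(c)$. An isolated vertex $A$ gives $e^i\chi_i$, since $\partial\gamma^\circ=0$. These vertices are the only source of the $\chi_i$, so the result is divisible by $e^1\wedge\dots\wedge e^n$.

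A vertex on a cycle needs a factor $d\bar z$. It therefore contributes $\partial_j\partial_kA^i(0)\,\psi^k_r\bar\omega_r$. Because of the factor $e^1\wedge\dots\wedge e^n$, only the $(0,1)$-part $R$ matters. Cycles of length $k\ge2$, with their symmetry factor $1/k$, give the $k$-th term of $\log W_X$.

It remains to consider cycles of length one. The regular part of $P$ on the diagonal is $\frac12\partial\rho$, where
$$\rho(z)=\lim_{w\to z}\big(G(w,z)-\log|u(w)-u(z)|^2\big).$$
The function $\rho$ is smooth on $X^\circ$ and has logarithmic singularities at $Z$. Stokes' theorem gives $\int_X\bar\omega_r\wedge\partial\rho=0$, so these cycles contribute nothing. Exponentiating the connected components proves the formula. ∎

### 6.2. The theta formula

**Lemma 6.2.** *The integral (1.1) converges absolutely and is continuous in $(\Omega,v)$. It is an even entire function of $v$, of order at most two, with $\sigma_\Omega(0)=1$. For block diagonal matrices,*
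$$\sigma_{\Omega_1\oplus\Omega_2}(v_1,v_2)=\sigma_{\Omega_1}(v_1)\,\sigma_{\Omega_2}(v_2).$$

*Proof.* The integrand is periodic by the functional equation of $\theta$. Kollár proved that $|\theta|^{-2c}$ is locally integrable for every $c<1$ and every $\Omega$ [Ko, Theorem 17.13]. By [DK, Theorem 0.2], $|\theta|^{-1}$ then depends continuously on $\Omega$ in $L^1_{\mathrm{loc}}$. This gives convergence and continuity. The other statements follow from the evenness, growth and multiplicativity of $\theta$. ∎

For $\mathbf a\in\mathbb H$, define an operator on $L^2(X)$ by
$$\mathsf K_{\mathbf a}f(z)=-\frac1{2\pi i}\int_wf(w)\,\mathbf a(w)\wedge P(w,z).$$
It kills constants and satisfies $\bar\partial\mathsf K_{\mathbf a}f\equiv f\mathbf a$ modulo $\mathbb H$. It has order $-1$, so it lies in every Schatten class of exponent greater than $2$.

Its regularized determinant $\det_3(1+x\mathsf K_{\mathbf a})$ is entire in $x$ and has order less than three. Its zeros are the negative reciprocals of the nonzero eigenvalues, with algebraic multiplicity [S, Chapter 9]. For small $x$,
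$$\log{\det}_3(1+x\mathsf K_{\mathbf a})=-\sum_{k\ge3}\frac{x^k}k\operatorname{Tr}(-\mathsf K_{\mathbf a})^k=-\sum_{k\ge3}\frac{x^k}k\,w_{r_1\dots r_k}a^{r_1}\cdots a^{r_k}.\tag{6.1}$$

**Theorem 6.3.** *Let $q(v)$ be the quadratic Taylor term of $\sigma_\Omega(v)$. Then*
$${\det}_3(1+\mathsf K_{\mathbf a_v})=e^{-q(v)}\sigma_\Omega(v).$$

*Proof.* We compare the zeros of both sides with those of a $g\times g$ determinant.

Fix $p_0\in X$. Let $N_v$ be the space of $(1,0)$-forms $\phi$, with at most a simple pole at $p_0$, such that $\bar\partial\phi=\mathbf a_v\wedge\phi$. It is $H^0(X,\omega_X(p_0)\otimes L^{-1})$, where $L$ is the line bundle of degree zero defined by $\bar\partial+\mathbf a_v$. So the $N_v$ form a holomorphic bundle of rank $g$ over $\mathbb C^g$. For a local holomorphic basis $\phi_1,\dots,\phi_g$, put
$$\delta(v)=\det\Big(\int_X\phi_r\wedge\bar\omega_s\Big).$$

*Step 1: the zeros of $\sigma_\Omega$.* Let $\mathrm{AJ}$ be the Abel–Jacobi map from $X^g$ to the Jacobian. Translate it so that $\theta\circ\mathrm{AJ}$ vanishes exactly when $h^0(p_1+\dots+p_g-p_0)>0$. The pullback of $dz^1\wedge\dots\wedge dz^g$ is the determinant of the forms $\omega_r(p_s)$.

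For general $p_2,\dots,p_g$, let $p_2+\dots+p_g+D$ be the canonical divisor containing them. It is the divisor of this determinant in the variable $p_1$. By Riemann's theorem, the divisor of $\theta\circ\mathrm{AJ}$ in $p_1$ is $p_0+D$. By symmetry, the quotient has only simple poles, along the divisors $p_s=p_0$.

Let $f_v$ be the integrand of (1.1). Away from its poles,
$$\bar\partial f_v=-\pi\,v^t(\operatorname{Im}\Omega)^{-1}d\bar z\cdot f_v.$$
Hence the $\mathfrak S_g$-invariant form $\Phi_v=\mathrm{AJ}^*(f_v\,dz^1\wedge\dots\wedge dz^g)$ lies in the line $\Lambda^gN_v$. It depends holomorphically on $v$ and is nonzero for every $v$. Since $\mathrm{AJ}$ has degree $g!$, the function $\sigma_\Omega(v)$ is a nonzero constant times
$$\int_{X^g}\Phi_v\wedge\mathrm{AJ}^*(d\bar z^1\wedge\dots\wedge d\bar z^g).$$
Therefore $\sigma_\Omega$ is $\delta$ times a nowhere vanishing holomorphic function.

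*Step 2: the zeros of $\det_3$.* Fix $v$, write $\mathbf a=\mathbf a_v$, and let $x=x_0+\epsilon$. The order of $\det_3(1+x\mathsf K_{\mathbf a})$ at $x_0$ is the dimension of the cokernel of $1+x\mathsf K_{\mathbf a}$ on $(C^\infty(X)/\mathbb C)[[\epsilon]]$. To see this, split off the generalized kernel of $1+x_0\mathsf K_{\mathbf a}$, which consists of smooth functions. On the complement the operator is invertible.

Identify $C^\infty(X)/\mathbb C$ with the space $C^\infty_{p_0}$ of functions vanishing at $p_0$. Compose with the isomorphism $\bar\partial:C^\infty_{p_0}\to\Omega^{0,1}(X)/\mathbb H$. The cokernel becomes
$$\Omega^{0,1}(X)[[\epsilon]]\Big/\Big((\bar\partial+x\mathbf a)\,C^\infty_{p_0}[[\epsilon]]+\mathbb H[[\epsilon]]\Big).$$
The quotient by the first summand alone is the formal family of spaces $H^1(X,L(-p_0))$. It is free of rank $g$, because $H^0(X,L(-p_0))=0$ for all $L$ of degree zero. By Serre duality it is dual to the family $N_{xv}$. The cokernel is thus presented by the matrix $(\int\phi_r\wedge\bar\omega_s)$, and its dimension is the order of $\delta(xv)$ at $x_0$.

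*Step 3.* The entire functions $\sigma_\Omega(xv)$ and $\det_3(1+x\mathsf K_{\mathbf a})$ have the same zeros, with multiplicity, and have order less than three. By Hadamard's theorem, their ratio is the exponential of a polynomial of degree at most two. The second function is $1+O(x^3)$, so this polynomial is $q(v)x^2$. ∎

Now let $Y$ be projective. Define
$$\langle c\rangle_X=\pm(2\pi i)^{-n}\int_Y\mathrm{Tr}_{\mathcal D}(c),\qquad c\in H^{\mathrm{ch}}_{n(g-1)}(X,Y).$$
The sign depends only on $n$, $g$ and the ordering of the odd variables. We choose it to cancel the sign in the next proof.

**Theorem 6.4.** *If $Y$ is projective with $\mathrm{ch}_2(Y)=0$, then $\langle s_{\mathbf a_v}\rangle_X=\mathrm{Wit}_{\Omega,v}(Y)$.*

*Proof.* Write $\mathbf a=\mathbf a_v$. By Theorem 6.1 and (4.2), the trace of $s_{\mathbf a}$ is the de Rham class of $T(e^{e^i\chi_i}s_{\mathbf a}W_X)$. Move the derivatives in the definition of $s_{\mathbf a}$ onto $W_X$. Up to the fixed sign, we get the $(n,n)$-part of $W_X$ after the substitution $\psi^k_r=a^re^k$.

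By (3.2), the term of length two in $\log W_X$ becomes a multiple of $\mathrm{ch}_2(Y)=0$. By (6.1), the remaining terms give
$$\prod_j{\det}_3(1+2\pi i\,x_j\mathsf K_{\mathbf a})^{-1}.$$
The factor $(2\pi i)^n$ in top degree cancels the normalization. Now apply Theorem 6.3. The exponential factor drops out because $\sum x_j^2=0$. ∎

In particular, the answer does not depend on $\mathcal D$, $\eta$ or $\mu$. Theorem 6.3 also shows that for any manifold $M$ with $p_1(M)=0$ rationally, $\mathrm{Wit}_{\Omega,v}(M)$ depends only on the pair $(X,\mathbf a_v)$ and not on the homology basis.

### 6.3. Pontryagin numbers

Fix $\tau$ in the upper half plane, and put $\nu=\operatorname{Im}\tau$ and $\Lambda=\mathbb Z+\tau\mathbb Z$. The characters of $\mathbb C/\Lambda$ are $\mathbf e_\lambda(z)=e^{\pi(\lambda\bar z-\bar\lambda z)/\nu}$, for $\lambda\in\Lambda$. For $k\ge1$ define
$$E_k(w)=\sum_{\lambda\in\Lambda\setminus0}\frac{|\mathbf e_\lambda(w)-1|^2}{|\lambda|^2\lambda^{2k}}.$$
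The next two lemmas are proved in the Appendix.

**Lemma 6.5.** *For $w\notin\Lambda$, let*
$$\Omega_t=\begin{pmatrix}\tau&w\\w&it\end{pmatrix},\qquad v=\Big(1,\frac{\operatorname{Im}w}\nu\Big),\qquad t'=t-\frac{(\operatorname{Im}w)^2}\nu.$$
*There is $\epsilon>0$ such that, as $t\to+\infty$ and uniformly for small $x$,*
$$\sigma_{\Omega_t}(xv)=\sigma_\tau(x)\Big(1+\frac\nu{4\pi^2t'}\sum_{k\ge1}E_k(w)x^{2k}\Big)+O(e^{-\epsilon t}).$$

**Lemma 6.6.** *The functions $E_1,E_2,\dots$ on $\mathbb C\setminus\Lambda$ are algebraically independent over $\mathbb C$.*

**Theorem 6.7.** *Fix $g\ge2$, and let $M$ be a closed oriented manifold. Suppose $\mathrm{Wit}_{\Omega,v}(M)=0$ for every period matrix $\Omega$ of a Riemann surface of genus $g$ and every $v$. Then all Pontryagin numbers of $M$ vanish.*

*Proof.* Every genus two Siegel matrix is a limit of period matrices. By separating degenerations, so is its block sum with $g-2$ elliptic periods. Lemma 6.2 therefore shows that $\mathrm{Wit}_{\Omega,v}(M)=0$ for every genus two Siegel matrix $\Omega$ and every $v\in\mathbb C^2$.

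Let $\dim M=4N$, and write $\log\sigma_\Omega(xv)=\sum_{k\ge1}\ell_k(\Omega,v)x^{2k}$. With $\mathsf s_k=\sum_jx_j^{2k}$,
$$\mathrm{Wit}_{\Omega,v}(M)=\int_M\exp\Big(-\sum_k\ell_k\mathsf s_k\Big)=Q_M(\ell_1,\dots,\ell_N).\tag{6.2}$$
The coefficients of the polynomial $Q_M$ are nonzero multiples of the numbers $\int_M\mathsf s_{k_1}\cdots\mathsf s_{k_m}$. These numbers span all Pontryagin numbers, so we must show that $Q_M=0$.

By Lemma 6.5 and Cauchy's estimates,
$$\ell_k(\Omega_t,v)=\ell_k(\tau,1)+\frac\nu{4\pi^2t'}E_k(w)+O(t^{-2}).$$
Suppose $Q_M\neq0$. Let $Q$ be the lowest nonzero homogeneous term in its Taylor expansion at $(\ell_k(\tau,1))_k$. Multiply (6.2) by $t'^{\deg Q}$ and let $t\to\infty$. We obtain $Q(E_1(w),\dots,E_N(w))=0$ for all $w\notin\Lambda$. This contradicts Lemma 6.6. ∎

## 7. Examples

### 7.1. Elliptic curves

Let $g=1$. By (8.1) below,
$$\sigma_\tau(x)=\frac{\theta_1(x)}{x\,\theta_1'(0)},$$
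where $\theta_1$ is the odd theta function. This differs from $\sigma(x)/x$, with $\sigma$ the Weierstrass function, by the exponential of a multiple of $x^2$. For $\eta=dz$ all the modules are vacuum modules, and $s_{\mathbf a}$ is a multiple of the vacuum. Theorems 6.1 and 6.4 then give the chiral homology form of Costello's theorem [C].

### 7.2. An intersection of three quadrics

Let $Y\subset\mathbb P^{11}$ be a smooth intersection of three quadrics, with hyperplane class $h$. It has dimension $8$, with $\int_Yh^8=8$ and $\mathsf s_k=(12-3\cdot4^k)h^{2k}$. Thus $\mathrm{ch}_2(Y)=0$, while $c_1(Y)=6h\ne0$. Theorem 6.4 and (6.2) give, in every genus,
$$\langle s_{\mathbf a_v}\rangle_X=864\,\big(6\ell_2^2+7\ell_4\big).$$

In genus one, with $v=1$, we have $\ell_k=-\frac1{2k}\sum_{\lambda\neq 0}\lambda^{-2k}$ for $k\ge2$. The trace then vanishes, by the classical identity $7\sum\lambda^{-8}=3(\sum\lambda^{-4})^2$. By Theorem 6.7, it does not vanish identically in any genus $g\ge2$.

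## 8. Appendix

### 8.1. Proof of Lemma 6.5

Let $\vartheta$ be the Riemann theta function of $\tau$. Consider the $\Lambda$-periodic functions
$$f(z)=\frac{\vartheta(z+x)}{\vartheta(z)}e^{2\pi ix\operatorname{Im}z/\nu},\qquad h(z)=\log|\vartheta(z)|-\frac{\pi(\operatorname{Im}z)^2}\nu.$$
The function $f$ has a pole at $z_*=(1+\tau)/2$, with residue $\kappa=\theta_1(x)/\theta_1'(0)$. As distributions on $\mathbb C/\Lambda$,
$$\partial_{\bar z}f=-\frac{\pi x}\nu f+\pi\kappa\,\delta_{z_*},\qquad\partial_z\partial_{\bar z}h=\frac\pi2\delta_{z_*}-\frac\pi{2\nu}.$$
Comparing Fourier coefficients, for small $x\neq0$ we get
$$f(z+z_*)=\kappa\sum_\lambda\frac{\mathbf e_\lambda(z)}{\lambda+x},\qquad h(z+z_*)=\text{const}-\frac\nu{2\pi}\sum_{\lambda\ne0}\frac{\mathbf e_\lambda(z)}{|\lambda|^2}.\tag{8.1}$$
In particular $\sigma_\tau(x)=\kappa/x$.

The theta function of $\Omega_t$ is $\sum_{m\in\mathbb Z}T_m$, where
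$$T_m=e^{-\pi m^2t+2\pi imz_2}\,\vartheta(z_1+mw).$$
Write $f_m=f(z_1+mw)$ and $h_m=h(z_1+mw)$. Since $(\operatorname{Im}\Omega_t)^{-1}v=(1/\nu,0)$, the integrand of $\sigma_{\Omega_t}(xv)$ is $\sum T_mf_m\big/\sum T_m$.

Choose the fundamental domain in which $z_1$ lies in a period parallelogram, $0\le\operatorname{Re}z_2\le1$, and
$$\varrho:=\operatorname{Im}z_2-\frac{\operatorname{Im}w}\nu\operatorname{Im}z_1+\frac{t'}2\in\Big[-\frac{t'}2,\frac{t'}2\Big].$$
The Haar measure is the product of the probability measures in these three variables. A direct computation gives
$$|T_m|=e^{\pi(\operatorname{Im}z_1)^2/\nu}\exp\big(-\pi m(m-1)t'-2\pi m\varrho+h_m\big).\tag{8.2}$$

*Only the terms $m=0,1$ matter.* Cut the domain into $O(t')$ boxes on which $\varrho$ varies by at most one. On each box, divide numerator and denominator by the constant $\max(1,e^{-2\pi\varrho_1})$, where $\varrho_1$ is a value of $\varrho$ there. The functions $e^h$ and $e^h|f|$ are bounded. By (8.2), the numerator is then bounded, and the terms with $m\ne0,1$ change numerator and denominator by $O(e^{-\pi t'})$. This also holds on slightly larger boxes.

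After translating $z_2$, the truncated denominator on each box has the form
$$\Theta^\flat=\alpha\,\vartheta(z_1)+\alpha'e^{2\pi iz_2}\vartheta(z_1+w),$$
where $(\alpha,\alpha')$ lies in a fixed compact subset of $\mathbb C^2\setminus0$.

No such function vanishes to second order at a point. Indeed, if $\Theta^\flat=\partial_{z_2}\Theta^\flat=0$, then both terms vanish. The two theta functions have no common zero, so one coefficient is zero. The other theta function has a simple zero, so $\partial_{z_1}\Theta^\flat\neq0$.

By compactness, the integrals of $|\Theta^\flat|^{-3/2}$ over the boxes are uniformly bounded. For large $t$ the same holds for the full denominator $\Theta$, by Cauchy's estimates. The inequality
$$\Big|\frac1\Theta-\frac1{\Theta^\flat}\Big|\le\sqrt2\,|\Theta-\Theta^\flat|^{1/2}\big(|\Theta|^{-3/2}+|\Theta^\flat|^{-3/2}\big)$$
shows that truncation changes $\sigma_{\Omega_t}(xv)$ by $O(e^{-\pi t'/2})$.

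*The truncated integral.* By the mean value property, the average of $(T_0f_0+T_1f_1)/(T_0+T_1)$ over $\operatorname{Re}z_2$ is $f_0$ if $|T_0|>|T_1|$, and $f_1$ if $|T_0|<|T_1|$. By (8.2), the first case occurs exactly when
$$\varrho>\varrho_0:=\frac{h_1-h_0}{2\pi}.$$
If $|\varrho_0|\le t'/2$, the average over $\varrho$ is therefore
$$\frac{f_0+f_1}2+\frac{(f_1-f_0)\varrho_0}{t'}.$$
The remaining $z_1$ lie in two discs of exponentially small radius. The integral of $(|f_0|+|f_1|)(1+|\varrho_0|)$ over those discs is exponentially small. Hence
$$\sigma_{\Omega_t}(xv)=\sigma_\tau(x)+\frac1{2\pi t'}\int_{\mathbb C/\Lambda}(f_1-f_0)(h_1-h_0)\,dz_1+O(e^{-\epsilon t}).$$

Since $f\in L^{3/2}$ and $h\in L^3$, Fejér summation justifies Parseval's formula. By (8.1), the integral equals
$$-\frac\nu{2\pi}\,\sigma_\tau(x)\sum_{\lambda\ne0}\frac{|\mathbf e_\lambda(w)-1|^2}{|\lambda|^2}\cdot\frac x{\lambda+x}.$$
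Expand in $x$. The odd powers cancel under $\lambda\mapsto-\lambda$, leaving $\frac\nu{2\pi}\sigma_\tau(x)\sum_{k\ge1}E_k(w)x^{2k}$. This proves the lemma. ∎

### 8.2. Proof of Lemma 6.6

By (8.1), as distributions,
$$\partial_{\bar w}^{2k}E_k=\frac{4\pi}\nu\Big(\frac\pi\nu\Big)^{2k}h(w+z_*)+\text{const}.$$
Near each $\lambda\in\Lambda$, the function $h(w+z_*)-\log|w-\lambda|$ is real analytic. The operator $\partial_{\bar w}^{2k}$ is elliptic. It follows that $E_k$ is real analytic on $\mathbb C\setminus\Lambda$, and that near each $\lambda$
$$E_k(w)=\kappa_k(\bar w-\bar\lambda)^{2k}\log|w-\lambda|+(\text{real analytic}),$$
with $\kappa_k\ne0$ independent of $\lambda$. Put
$$\mathbf E=(E_1,\dots,E_N),\qquad\mathbf u_\lambda(w)=\big(\kappa_k(\bar w-\bar\lambda)^{2k}\big)_{k=1}^N.$$

Suppose $Q(\mathbf E)=0$ for a polynomial $Q$. We claim that for all $\lambda_1,\dots,\lambda_m\in\Lambda$ and all $\alpha_j\in\mathbb C$,
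$$Q\Big(\mathbf E(w)+\sum_{j=1}^m\alpha_j\mathbf u_{\lambda_j}(w)\Big)=0\quad\text{on }\mathbb C\setminus\Lambda.\tag{8.3}$$

Assume (8.3) holds for some $m$, and take any $\lambda\in\Lambda$. Near $\lambda$, its left side is a polynomial in $\log|w-\lambda|$ with real analytic coefficients. Restricting to rays through $\lambda$ and comparing lowest order terms shows that every coefficient vanishes. We may therefore replace $\log|w-\lambda|$ by $\log|w-\lambda|+\alpha$. This gives (8.3) near $\lambda$, with the additional term $\alpha\mathbf u_\lambda$. The identity extends to the connected set $\mathbb C\setminus\Lambda$ by analyticity. The claim follows by induction.

Choose $w\notin\Lambda$ and $\lambda_1,\dots,\lambda_N$ so that the numbers $(\bar w-\bar\lambda_j)^2$ are distinct. By the Vandermonde determinant, the vectors $\mathbf u_{\lambda_j}(w)$ span $\mathbb C^N$. Then (8.3) gives $Q=0$. ∎
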